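# A dichotomy for the typical growth of the number of periodic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the periodic points of a typical $C^\infty$ map of a closed manifold grow in one of two ways: either at an exponential rate bounded by the topological entropy, or, along a subsequence, as fast as any sequence prescribed in advance. This holds in every dimension and on the whole space of maps or diffeomorphisms. It holds both for topologically generic maps and for almost every parameter of a generic family, which are the two settings of the questions of Smale, Bowen and Arnold. On surfaces, a typical failure of Bowen's entropy formula forces infinitely many sinks or sources, or infinitely many elliptic orbits in the area-preserving case. We also show that arbitrarily fast growth is impossible for real-analytic area-contracting maps of the disc.

## Introduction and statement of the main results

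Let $M$ be a closed manifold of dimension $d\ge 1$ and let $f\in C^\infty(M,M)$. Put
$$\mathrm{Per}_n f=\{x\in M: f^n(x)=x\},\qquad \mathrm{gr}(f)=\limsup_{n\to\infty}\frac1n\log^+\mathrm{Card}\,\mathrm{Per}_n f .$$
Artin and Mazur [AM65] proved that, for a dense set of maps, the isolated periodic points grow at most exponentially. For Axiom A diffeomorphisms, Bowen [Bo71] identified $\mathrm{gr}(f)$ with the topological entropy. We say that $f$ satisfies *Bowen's inequality* if
$$\mathrm{gr}(f)\le h_{top}(f).\tag{B}$$
Smale [Sm67] and Bowen [Bo78] asked how much of this survives for a generic map, that is, on a countable intersection of open and dense sets. Arnold [Ar04, Problems 1992-13 and 1994-47] conjectured an exponential bound in the following sense, which goes back to Kolmogorov.

**Definition 0.1.** Let $B_k$ be the closed unit ball of $\mathbb R^k$. A *family* $(f_p)_{p\in B_k}$ is an element of $C^\infty(B_k\times M,M)$. A property is *typical* if, for a generic family, $f_p$ has it for Lebesgue almost every $p$.

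We allow $k=0$. Then $B_0$ is a point of mass one, and typical means generic.

The expected bounds can fail as badly as possible. Given a sequence of integers $(a_n)_n$, we say that $f$ has *fast growth* if
$$f^n \text{ has at least } a_n \text{ non-degenerate fixed points, for infinitely many } n.\tag{$\star$}$$
Here non-degenerate means that $1$ is not an eigenvalue of $Df^n$, so these points are isolated. Kaloshin [Ka00] discovered that $(\star)$ is generic in Newhouse domains. Other open sets and regularities were treated in [BDF08, Tu15, Be21, AST21]. For families, Asaoka [As17] obtained $(\star)$ among area-preserving maps, and Berger [Be21] obtained it among dissipative maps in finite smoothness. Berger [Be26] has just disproved Arnold's conjecture in class $C^\infty$, using his work with Biebler [BB26].

Upper bounds are scarcer. Martens, de Melo and van Strien [MMS92] settled dimension one. Kaloshin and Hunt [KH07] proved a stretched exponential bound for a different notion of typicality, prevalence. Burguet [Bu20] on surfaces, and Luo, Ma and Yang [LMY26] in every dimension, proved (B) when one counts only the periodic points whose Lyapunov exponents stay away from zero.

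The counterexamples above live in particular open sets, and the last two results leave out the weakly hyperbolic orbits that cause them. So the global question remains:

**Problem 0.2.** Which growths can be typical? Can the typical growth on some open set be exponential with a rate larger than the entropy? Can it be superexponential and yet bounded by a fixed sequence?

Our two main results show that no such intermediate regime exists.

**Theorem A.** *The space $C^\infty(M,M)$ contains two disjoint open sets $\mathcal B$ and $\mathcal F$, with dense union, such that:*

1. *every $f\in\mathcal B$ satisfies (B);*
2. *for every sequence $(a_n)_n$, a generic $f\in\mathcal F$ satisfies $(\star)$.*

*The set $\mathcal B$ consists of the maps which are not limits of maps $g$ having an arc in some $\mathrm{Per}_m\,g$.*

Thus a qualitative bound improves by itself to the sharp one: if all the maps of an open set have finitely many periodic points of each period, then they all satisfy (B). This applies to $C^\infty$-structurally stable diffeomorphisms, with no appeal to hyperbolicity.

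**Theorem B.** *Let $k\ge0$ and let $(a_n)_n$ be any sequence. For a generic family $(f_p)_{p\in B_k}$ and almost every $p$, the map $f_p$ satisfies (B) or $(\star)$.*

So wherever Arnold's conjecture holds, it holds with Bowen's exponent, and wherever it fails, no other bound can replace it. Diffeomorphisms form an open subset of $C^\infty(M,M)$, so both theorems apply to them. On surfaces we can say more about each alternative.

**Corollary A.** *Let $M$ be a surface, $k\ge 0$, and $(a_n)_n$ any sequence. For a generic family of diffeomorphisms and almost every $p$, one of the following holds:*

1. *Bowen's formula $\mathrm{gr}(f_p)=h_{top}(f_p)$ is satisfied. If this number is positive, every weak limit of the uniform measures on $\mathrm{Per}_nf_p$, along a sequence of $n$ realizing $\mathrm{gr}(f_p)$, has maximal entropy.*
2. *The map $f_p$ satisfies $(\star)$ and has infinitely many sinks or sources.*

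**Corollary B.** *Theorems A and B and Corollary A hold among the area-preserving diffeomorphisms of a closed symplectic surface, with elliptic orbits in place of sinks or sources. A generic such diffeomorphism satisfies Bowen's formula if and only if it has no elliptic periodic orbit.*

The "only if" part was known [GT10].

All these statements follow from one perturbation result, Theorem 1.2. Any family can be approximated by one which has a persistent arc of periodic points at nearly all the parameters where (B) failed. In [Ka00, Be21, Be26], such arcs are built from tangencies or blenders. Here we have no geometric model, and we extract the arcs from the mere number of periodic points.

The proof has three steps. First, Yomdin's theory gives a path along which $f^n$ is very close to the identity. Second, we must perturb near this path without meeting its other iterates, which may come back extremely close. This difficulty is familiar from [KH07], and as there we pass to a shorter period. Each such passage costs precision, and we can afford only a bounded number of them. The key observation is Lemma 2.4: repeated passages use up distinct eigenvalues of a single matrix, so their number is bounded in terms of the dimension. Third, semialgebraic geometry assembles the paths found at individual parameters into smooth families of arcs.

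The analytic category behaves differently. Area-contracting maps of the closed unit disc $\mathbb D$ contain Newhouse domains, where $(\star)$ is $C^\infty$-generic (see [Ka00] and the introduction of [Bu20]). This has no analytic counterpart.

**Theorem C.** *Let $f$ be real-analytic near $\mathbb D$, with $f(\mathbb D)\subset\operatorname{int}\mathbb D$ and $|\det Df|<1$ on $\mathbb D$. Then there is $C$ such that $\mathrm{Card}\,\mathrm{Per}_n(f|_{\mathbb D})\le\exp(e^{Cn})$ for every $n\ge1$.*

We do not treat finite smoothness, or the converse of (B) beyond surface diffeomorphisms. We do not know whether Theorem C is sharp. Nor do we decide which alternative of Theorem B is typical for area-contracting surface diffeomorphisms. Corollary A shows that, for these maps, Arnold's conjecture would follow from Palis's conjecture that there are typically finitely many sinks.

## 1. From periodic arcs to the two dichotomies

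In this section we state the perturbation result, and deduce Theorems A and B and Corollary A from it.

### 1.1. Local growth of the number of periodic points

We embed $M$ in some $\mathbb R^{d'}$ and use the ambient distance. The dynamical balls are
$$B_n(x,\rho)=\{y\in M: |f^i(y)-f^i(x)|<\rho \text{ for } 0\le i\le n\}.$$
Following Burguet [Bu20, §2], put
$$\mathrm{gr}^*(f)=\inf_{\rho>0}\ \limsup_{n\to\infty}\frac1n\log^+\sup_{x\in M}\mathrm{Card}\big(\mathrm{Per}_nf\cap B_n(x,\rho)\big).$$
Covering $M$ by dynamical balls gives $\mathrm{gr}(f)\le h_{top}(f)+\mathrm{gr}^*(f)$. Hence $\mathrm{gr}^*(f)=0$ implies (B).

For a family $f=(f_p)_p$, let
$$E(f)=\{p\in B_k:\mathrm{gr}^*(f_p)>0\}.$$
This set is Borel. Indeed, for fixed $n,\rho,j$, the parameters at which some $B_n(x,\rho)$ contains $j$ points of $\mathrm{Per}_nf_p$ form the projection of a $\sigma$-compact set.

### 1.2. Persistent periodic arcs

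**Definition 1.1.** A family $(g_p)_p$ has a *persistent periodic arc* of period $m$ over an open ball $V$ of parameters if there are an interval $J$, a chart domain $O\subset M$ and a smooth family of embeddings $(\gamma_p:J\to O)_{p\in V}$ such that
$$g_p^m\circ\gamma_p=\gamma_p\qquad\text{and}\qquad g_p^a(\gamma_p(J))\cap O=\emptyset\quad\text{for }0<a<m .$$

The following is proved in Sections 2 and 3.

**Theorem 1.2.** *Let $f$ be any family and let $\eta>0$. Arbitrarily close to $f$, there is a family $g$ which has persistent periodic arcs over finitely many disjoint open balls $V_i\subset B_k$ satisfying $\mathrm{Leb}\big(E(f)\setminus\bigcup_iV_i\big)<\eta$.*

As in [Ka00, Be21], an arc unfolds into any number of periodic orbits.

**Lemma 1.3.** *Let $g$ have a persistent periodic arc of period $m$ over $V$. Let $Y\subset V$ be Borel and let $L\ge1$. After an arbitrarily small perturbation supported over $V$, the map $g_p$ has $L$ hyperbolic periodic orbits of period $m$, for all $p$ in a subset of $Y$ of measure at least $\frac13\mathrm{Leb}\,Y$. If $d=2$, these orbits can be chosen to be sinks or sources.*

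*Proof.* Take a compact set $V'\subset V$ which contains at least two thirds of the measure of $Y$. Choose distinct $t_1,\dots,t_{2L}\in J$ and put $x_i(p)=\gamma_p(t_i)$. These points lie on distinct orbits, since each of their orbits meets $O$ once.

Let $(\xi_p)_p$ be a smooth family of vector fields, compactly supported in $V\times O$, such that in the chart $\xi_p(x)=x-x_i(p)$ near $x_i(p)$ whenever $p\in V'$. Compose $g_p$ on the left with the time $\tau$ map of $\xi_p$. For $p\in V'$, the $2L$ orbits are unchanged and their multipliers are multiplied by $e^\tau$. For each such $p$, they are all hyperbolic except for finitely many $\tau$. By Fubini's theorem, for almost every $\tau$ they are hyperbolic at almost every $p\in V'$.

If $d=2$, the multipliers of $x_i(p)$ before the perturbation are $1$ and a real number $\lambda_i(p)$. For each $p$, either $L$ of the numbers $|\lambda_i(p)|$ are at most $1$, or $L$ of them exceed $1$. One of these cases occurs on at least half of the measure of $Y\cap V'$. In the first, $\tau<0$ gives $L$ sinks. In the second, $\tau>0$ gives $L$ sources. ∎

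### 1.3. Proofs of Theorems A and B and of Corollary A

Fix $(a_n)_n$. Let $\mathcal O_N$ be the open set of maps $f$ such that $f^n$ has at least $a_n$ non-degenerate fixed points for some $n\ge N$. When $d=2$, let $\mathcal O'_N$ be the open set of maps with at least $N$ sinks or sources. We apply Theorem 1.2, and then Lemma 1.3 over each ball with $L=\max(a_{Nm},N)$. This gives:

**Fact 1.4.** *Let $\mathcal O$ be one of the sets $\mathcal O_N,\mathcal O'_N$. Let $f$ be a family and let $Y\subset E(f)$ be Borel. There are families $g$ arbitrarily close to $f$ such that*
$$\mathrm{Leb}\{p\in Y: g_p\in\mathcal O\}\ge\tfrac14\mathrm{Leb}\,Y.$$

*Proof of Theorem A.* Let $\mathcal A$ be the set of maps having an arc in some $\mathrm{Per}_m$. Let $\mathcal B$ be the complement of $\overline{\mathcal A}$, and $\mathcal F$ the interior of $\overline{\mathcal A}$. These open sets are disjoint and their union is dense.

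By Theorem 1.2 with $k=0$, a map with $\mathrm{gr}^*>0$ belongs to $\overline{\mathcal A}$. This proves (1). Every map of $\mathcal A$ has $\mathrm{gr}^*=\infty$, so by Fact 1.4 it lies in the closure of each $\mathcal O_N$. Hence $\bigcap_N\mathcal O_N$ is residual in $\mathcal F$, which proves (2). ∎

*Proof of Theorem B.* Let $\mathcal O$ be as in Fact 1.4, and put $G(f)=\{p:f_p\in\mathcal O\}$. Every compact subset of $G(f)$ is contained in $G(g)$ for $g$ close to $f$. So $f\mapsto\mathrm{Leb}\,G(f)$ is lower semicontinuous, and its continuity points form a residual set.

Let $f$ be a continuity point and put $Y=E(f)\setminus G(f)$. Fact 1.4 gives families $g^{(j)}\to f$ with
$$\liminf_j\mathrm{Leb}\,G(g^{(j)})\ge\mathrm{Leb}\,G(f)+\tfrac14\mathrm{Leb}\,Y .$$
Hence $\mathrm{Leb}\,Y=0$.

There are countably many sets $\mathcal O$. So for a generic family and almost every $p\in E(f)$, the map $f_p$ belongs to all of them, and in particular it satisfies $(\star)$. For $p\notin E(f)$, it satisfies (B). ∎

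*Proof of Corollary A.* The previous proof gives alternative (2) at almost every $p\in E(f)$. If $p\notin E(f)$, then (B) holds, and the converse inequality is Katok's theorem [Kat80]. Finally, by [Bu20, §2], the limit measures in alternative (1) have entropy at least $\mathrm{gr}(f_p)-\mathrm{gr}^*(f_p)=h_{top}(f_p)$. ∎

## 2. Almost periodic paths from an excess of periodic points

### 2.1. Setting and semialgebraic tools

Fix finitely many charts of $M$, each defined on a neighborhood of $[-3,3]^d$, such that the cubes $[-1,1]^d$ cover $M$. We extend the map or family under study to a map $\mathbb R^k\times\mathbb R^{d'}\to\mathbb R^{d'}$ with bounded derivatives of every order, such that each $f_p$ sends $M$ into $M$. By Faà di Bruno's formula and induction, for every $R$ there is $A\ge 2$ such that, for all $n\ge1$,
$$\text{the derivatives of orders }1,\dots,R\text{ of }(p,x)\mapsto f_p^n(x)\text{ are bounded by }A^n,\tag{2.1}$$
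whether they are read in $\mathbb R^{d'}$ or in the charts.

A semialgebraic set has *bounded complexity* if the ambient dimension and the number and degrees of the polynomials defining it are bounded. No condition is put on the coefficients. Such a set has a bounded number of connected components, and they are path connected. Sets defined from it by a fixed first order formula also have bounded complexity [BCR98]. We use two classical theorems.

**Theorem 2.1** (Yomdin–Gromov algebraic lemma [Gr87, Bu08]). *Let $S$ be a compact semialgebraic subset of a unit cube, of dimension at most $j$, and let $R\ge1$. Then $S$ is the union of the images of continuous maps $\psi:[0,1]^j\to S$ which are analytic in the open cube, with derivatives of orders $1,\dots,R$ bounded by $1$. Their number is bounded in terms of $R$ and of the complexity of $S$.*

**Theorem 2.2** (Yomdin [Yo87, Gr87]; see also [LMY26, Lemma 2.3 and §4.1]). *Let $f\in C^\infty(M,M)$, $R\ge1$ and $\epsilon>0$. There are $\rho,C>0$ such that every $B_n(x,\rho)$ is covered by the images of at most $Ce^{\epsilon n}$ continuous maps $\psi:[0,1]^d\to M$ with the following property. In the open cube, $\psi$ and $f^n\circ\psi$ are $C^R$, with derivatives of orders $1,\dots,R$ bounded by $1$.*

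In the rest of this section, $f$ is a single map.

### 2.2. Existence of almost periodic paths

**Lemma 2.3.** *Assume $\mathrm{gr}^*(f)>0$, and let $Q,K\ge1$ be integers. For arbitrarily large $n$, there are $0<\delta\le e^{-Kn}$ and a path in $M$ of diameter at least $\delta$ along which $|f^n(x)-x|\le\delta^Q$.*

*Proof.* Put $\Phi=f^n-\mathrm{id}$, with values in $\mathbb R^{d'}$, and let $R=Q+2$. After increasing $K$, we can assume by (2.1) that the $R$-th derivative of $\Phi$ in the charts is bounded by $e^{Kn}$.

Let $\nu$ bound the number of components of the sets
$$\{z\in B:|P(z)|^2\le c^2|z-z_0|^{2R}\},$$
where $B\subset\mathbb R^d$ is a closed ball, $c\in\mathbb R$, and $P:\mathbb R^d\to\mathbb R^{d'}$ is a polynomial of degree less than $R$. Let $c_d$ be such that every bounded set $Z\subset\mathbb R^d$ is a union of $c_d$ subsets of diameter at most $\frac14\operatorname{diam}Z$. Put $N=2c_d^{\nu}$.

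*Case 1: for infinitely many $n$, in one of the charts, some ball $B\subset[-3,3]^d$ of diameter $e^{-Kn}$ contains a set $Z_0$ of $N$ points of $\mathrm{Per}_nf$.*

By the pigeonhole principle, there are sets $Z_0\supset Z_1\supset\dots\supset Z_\nu$ with $\operatorname{diam}Z_{i+1}\le\frac14\operatorname{diam}Z_i$ and $\mathrm{Card}\,Z_\nu\ge2$. Fix $z_*\in Z_\nu$, and let $z_i$ be a point of $Z_i$ farthest from $z_*$. Then
$$0<|z_{i+1}-z_*|\le\tfrac12|z_i-z_*|.$$
Let $P$ be the Taylor polynomial of degree $R-1$ of $\Phi$ at $z_*$. The $\nu+1$ points $z_i$ are zeros of $\Phi$, so they belong to
$$S=\{z\in B:|P(z)|\le e^{Kn}|z-z_*|^R\}.$$
Two of them, $z_i$ and $z_j$ with $i<j$, are joined by a path in $S$. Put $s=|z_i-z_*|\le e^{-Kn}$. Follow the path from $z_j$ until its distance to $z_*$ first equals $s$. This piece has diameter at least $s/2$ in the chart, and along it
$$|\Phi|\le2e^{Kn}s^R\le2s^{Q+1}.$$
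Its diameter in $M$ is at least $\delta=cs$, where $0<c\le1$ depends only on the charts. For $n$ large, we have $2s^{Q+1}\le\delta^Q$.

*Case 2: otherwise.* Put $\delta=e^{-(K+1)n}$. For all large $n$, every subset of $M$ of diameter at most $2\delta$ contains fewer than $N$ points of $\mathrm{Per}_nf$. We now use connected pieces of a sublevel set of $\Phi$ in a Yomdin chart, as is done in [LMY26].

Choose $\epsilon>0$ with $4\epsilon<\mathrm{gr}^*(f)$, and then $R'$ with $R'\epsilon/d>(K+1)Q$. Apply Theorem 2.2 with $R'$ and $\epsilon$. For infinitely many $n$, some $B_n(x,\rho)$ contains at least $e^{4\epsilon n}$ points of $\mathrm{Per}_nf$. Cut the domain of each map $\psi$ into cubes of side comparable to $e^{-\epsilon n/d}$. This gives $O(e^{2\epsilon n})$ cubes in all. So for one of them, say $\Delta$, the image $\psi(\Delta)$ contains at least $e^{\epsilon n}$ points of $\mathrm{Per}_nf$. At least $e^{\epsilon n}/N$ of these are pairwise $\delta$-separated.

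On $\Delta$, the map $\Phi\circ\psi$ differs from a polynomial $P$ of degree less than $R'$ by at most $\beta=O(e^{-R'\epsilon n/d})$. The set $\{z\in\Delta:|P(z)|\le\beta\}$ contains the zeros of $\Phi\circ\psi$ in $\Delta$, and its number of components is bounded independently of $n$. So for $n$ large, two of the separated points are joined by the image of a path in this set. Along that image, $|\Phi|\le2\beta\le\delta^Q$. ∎

### 2.3. Choice of the period

The next lemma replaces $n$ by a divisor at which the return is much closer than all the earlier ones. It is essential that the number of scales $t_i$ does not depend on $n$.

**Lemma 2.4.** *There is $K_0$, depending only on $f$, with the following property. Let $Q\ge2$, $n\ge1$ and $0<t_0\le e^{-K_0n}$, and put $t_{i+1}=t_i^Q$. If $x\in M$ satisfies $|f^n(x)-x|\le t_{2d'+2}$, then there are a divisor $m$ of $n$ and an index $0\le i\le2d'$ such that*
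$$|f^m(x)-x|\le t_i^{Q-1}\qquad\text{and}\qquad|f^a(x)-x|\ge t_i^2\quad\text{for }0<a<m.$$

*Proof.* Let $A$ be given by (2.1) with $R=2$. We write $u\lesssim v$ if $u\le e^{Cn}v$, where $C$ depends only on $A$ and $d'$. The constant $K_0$ is taken large with respect to these constants.

Put $x_a=f^a(x)$ for $0\le a<n$, and read the index $a$ in $\mathbb Z/n\mathbb Z$. The function
$$U(a)=\max_b|x_{b+a}-x_b|$$
is even and subadditive on $\mathbb Z/n\mathbb Z$. For $0\le a<n$, it satisfies
$$|f^a(x)-x|\le U(a)\le A^n\big(|f^a(x)-x|+|f^n(x)-x|\big).$$
The subgroup generated by $\{a:U(a)\le t_i\}$ is $m_i\mathbb Z/n\mathbb Z$ for a divisor $m_i$ of $n$. These subgroups decrease with $i$, so $m_i$ divides $m_{i+1}$. Every element of such a subgroup is a sum of at most $n$ generators. Hence
$$|f^a(x)-x|\le nt_i\qquad\text{if } m_i\mid a,\quad 0\le a\le n,\quad i\le 2d'+2.\tag{2.2}$$
Outside this subgroup we have $U>t_i$. Hence
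$$|f^a(x)-x|\ge A^{-n}t_i-t_i^2\ge\tfrac12A^{-n}t_i\qquad\text{if } m_i\nmid a,\quad 0<a<n,\quad i\le2d'+1.\tag{2.3}$$
If $m_i=m_{i+1}$ for some $i\le2d'$, the lemma follows with $m=m_i$, from (2.2) at $i+1$ and (2.3) at $i$.

Assume therefore that $m_i<m_{i+1}$ for all $i\le2d'$. We will find $d'+1$ distinct eigenvalues of the $d'\times d'$ matrix $T=Df^{m_0}(x)$, which is absurd.

By (2.2) and the chain rule,
$$\|Df^{sm_0}(y)-T^s\|\lesssim t_0\qquad\text{whenever } sm_0\le n\text{ and }|y-x|\le nt_0.\tag{2.4}$$
Put $q_i=m_i/m_0$. For even $i\le2d'$, consider the polynomial
$$\pi_i(z)=\frac{z^{q_{i+2}}-1}{z^{q_i}-1}=\sum_{0\le s<q_{i+2}/q_i}z^{sq_i}$$
and the vector $v=f^{m_i}(x)-x$. By (2.2) and (2.3), we have $|v|\le nt_0$ and $t_{i+1}\lesssim|v|$. Now write
$$f^{m_{i+2}}(x)-x=\sum_{0\le s<q_{i+2}/q_i}\big(f^{sm_i}(x+v)-f^{sm_i}(x)\big).$$
The left side has norm at most $nt_{i+2}\le nt_0t_{i+1}\lesssim t_0|v|$. By (2.4), the right side differs from $\pi_i(T)v$ by a vector of norm $\lesssim t_0|v|$. Hence $|\pi_i(T)v|\lesssim t_0|v|$.

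Since $v\neq0$ and $\|\pi_i(T)\|\lesssim1$, it follows that $|\det\pi_i(T)|\lesssim t_0$. So $T$ has a complex eigenvalue $\lambda_i$ with
$$|\pi_i(\lambda_i)|\lesssim t_0^{1/d'},\qquad\text{and therefore}\qquad|\lambda_i^{q_{i+2}}-1|\lesssim t_0^{1/d'}.$$
For $K_0$ large, both left sides are smaller than $1/(10n)$.

Let $i<j\le 2d'$ be even. Then $q_{i+2}$ divides $q_j$. So $\pi_j(\lambda_i)$ is a nonempty sum of powers of $\lambda_i^{q_{i+2}}$ with exponents at most $n$, and each of these has real part at least $\frac12$. Thus
$$|\pi_j(\lambda_i)|\ge\tfrac12>|\pi_j(\lambda_j)|.$$
The eigenvalues $\lambda_0,\lambda_2,\dots,\lambda_{2d'}$ are therefore distinct. ∎

### 2.4. Degenerate maps

From now on, $\ell$ denotes a power of $\frac12$. Define the compact set
$$X_Q(f,m,\ell)=\big\{x\in M:\ |f^m(x)-x|\le\ell^Q\ \text{ and }\ |f^a(x)-x|\ge\ell\text{ for }0<a<m\big\}.$$

**Definition 2.5.** The map $f$ is *$(m,\ell,Q)$-degenerate* if, in one of the charts, one of the coordinate projections sends $X_Q(f,m,\ell)\cap[-2,2]^d$ onto a set of Lebesgue measure at least $\ell$.

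**Proposition 2.6.** *Assume $\mathrm{gr}^*(f)>0$. For all integers $Q,K\ge1$, there are pairs $(m,\ell)$, with $\ell\le e^{-Km}$ and $\ell$ arbitrarily small, such that $f$ is $(m,\ell,Q)$-degenerate.*

*Proof.* We can assume $K\ge K_0$. Put $Q_1=2Q+1$. Lemma 2.3, applied with the exponent $2Q_1^{2d'+2}$, gives a large $n$, a number $\delta\le e^{-Kn}$ and a path. We shorten the path so that its diameter is $\delta$. It then lies in the cube $[-2,2]^d$ of some chart, and one of its coordinate projections has length at least $c\delta$, where $c>0$ depends only on the charts.

Let $t_0\in[\delta^2,\delta]$ be a power of $\frac12$, and put $t_{i+1}=t_i^{Q_1}$. Along the path we have $|f^n(x)-x|\le t_{2d'+2}$. By Lemma 2.4, the path is covered by the sets $X_Q(f,m,t_i^2)$ with $m\le n$ and $i\le2d'$. So one of these sets meets the path in a set whose projection has measure at least
$$\frac{c\delta}{(2d'+1)n}\ge\delta^2\ge t_i^2 .$$
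We take $\ell=t_i^2$, which satisfies $\ell\le e^{-Kn}\le e^{-Km}$. ∎

## 3. Perturbation of degenerate families to persistent periodic arcs

This section proves Theorem 1.2. Proposition 2.6 gives no regularity with respect to the parameter. We recover this regularity by removing a small set of parameters.

**Proposition 3.1.** *Let $f$ be a family, $r\ge1$ and $0<\theta<1$. There are integers $Q,K\ge 1$ and $0<\ell_0<1$ such that, for every pair $(m,\ell)$ with $\ell\le\min(\ell_0,e^{-Km})$, there is a set $Z_{m,\ell}\subset B_k$ of measure at most $\ell$ with the following property.*

*If $p_0\in B_k\setminus Z_{m,\ell}$ and $f_{p_0}$ is $(m,\ell,Q)$-degenerate, then there are $0<\sigma\le\ell$ and a smooth family $(h_p)_p$ of diffeomorphisms of $M$ such that:*

1. *$(h_p)_p$ is $\ell$-close to the identity in $C^r$, and $h_p=\mathrm{id}$ when $|p-p_0|\ge\sigma$;*
2. *$(h_p\circ f_p)_p$ has a persistent periodic arc over the ball $B(p_0,\theta\sigma)$.*

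*Proof.* Put
$$b=2(k+d)+3,\qquad\kappa=\ell^b,\qquad\sigma=\kappa^3,$$
and fix any $Q\ge6br+6$. By (2.1), we can choose $K$ so that, whenever $\ell\le e^{-Km}$ and $a\le m$, the derivatives of orders $1,\dots,Q+1$ of $(p,x)\mapsto f_p^a(x)$ are at most $\ell^{-1/2}$. Below, $C$ and $c$ denote positive constants independent of $m$, $\ell$ and $p_0$. The number $\ell_0$ is taken small with respect to them.

**Step 1: semialgebraic models.** Fix a chart and one of its coordinates, which we call $x_1$. Put $\pi(p,x)=(p,x_1)\in\mathbb R^{k+1}$. Cut $[-1,1]^k\times[-2,2]^d$ into cubes of side $\ell^2$. Keep only the cubes $\Delta$ which contain a point $(p_*,x_*)$ with $x_*\in X_Q(f_{p_*},m,\ell)$. There are at most $C\ell^{-2(k+d)}$ of them. On such a cube,
$$|f_p^a(x)-x_*|\ge\ell-C\ell^{3/2}\ge\ell/2\qquad\text{for }(p,x)\in\Delta\text{ and }0<a<m.\tag{3.1}$$

On $\Delta$, the map $(p,x)\mapsto f_p^m(x)-x\in\mathbb R^{d'}$ differs by at most $\ell^Q$ from its Taylor polynomial $P$ of degree $Q$. Put
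$$S=\{z\in\Delta:|P(z)|\le2\ell^Q\}.$$
This set contains every $(p,x)\in\Delta$ such that $x\in X_Q(f_p,m,\ell)$, and
$$|f_p^m(x)-x|\le3\ell^Q\qquad\text{for }(p,x)\in S.\tag{3.2}$$

Take the lexicographically smallest point in each fiber of $\pi|_S$, and let $S'\subset S$ be the closure of the set of these points. Then $S'$ is compact and semialgebraic of bounded complexity, $\dim S'\le k+1$, and $\pi(S')=\pi(S)$. By Theorem 2.1, $S'$ is covered by the images of at most $C$ maps $\psi:[0,1]^{k+1}\to S'$ whose derivatives of orders $1,\dots,2r$ are bounded by $1$.

**Step 2: removal of parameters.** This is a quantitative Sard argument, in the manner of [Bu11]. Call $u\in[0,1]^{k+1}$ *regular* for $\psi$ if its distance to the boundary is at least $\kappa$ and $|\det D(\pi\circ\psi)(u)|\ge\kappa$. By the area formula, $\pi\circ\psi$ sends the non-regular points onto a set of measure at most $C\kappa$.

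Let $W\subset\mathbb R^k\times\mathbb R$ be the union of these sets over all charts, coordinates, cubes $\Delta$ and maps $\psi$. Then
$$\mathrm{Leb}\,W\le C\kappa\,\ell^{-2(k+d)}=C\ell^3 .$$
Let $Z_{m,\ell}$ be the set of $p\in B_k$ such that $\{t:(p,t)\in W\}$ has measure at least $\ell$. By Fubini's theorem, $\mathrm{Leb}\,Z_{m,\ell}\le C\ell^2\le\ell$.

**Step 3: a smooth family of almost periodic arcs.** Let $p_0\notin Z_{m,\ell}$ be such that $f_{p_0}$ is $(m,\ell,Q)$-degenerate. We work with the chart and the coordinate given by Definition 2.5. The projection of $X_Q(f_{p_0},m,\ell)\cap[-2,2]^d$ contains some $t_0$ with $(p_0,t_0)\notin W$. So $(p_0,t_0)=\pi\circ\psi(u)$ for a cube $\Delta$, one of its maps $\psi$, and a regular point $u$.

We have $\|D(\pi\circ\psi)(u)^{-1}\|\le C/\kappa$. By the inverse function theorem, $\pi\circ\psi$ has a smooth local inverse on the ball of radius $c\kappa^2$ about $(p_0,t_0)$, whose derivatives of order $j\le2r$ are bounded by $C\kappa^{-2j}$. Composing this inverse with $\psi$ gives a smooth map $\gamma$ such that
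$$(p,\gamma(p,t))\in S\qquad\text{and}\qquad\text{the coordinate } x_1\text{ of }\gamma(p,t)\text{ equals }t.$$
In the chart, put
$$w(p,t)=f_p^m(\gamma(p,t))-\gamma(p,t).$$
We restrict these maps to $|p-p_0|\le2\sigma$ and $|t-t_0|\le2\sigma$. Let $\|\cdot\|_j$ denote the $C^j$ norm in the rescaled variables $(p-p_0)/\sigma$ and $(t-t_0)/\sigma$.

Since $\sigma\le\kappa^2$, we have $\|\gamma\|_{2r}\le C$, and hence $\|w\|_{2r}\le C\ell^{-1/2}$. By (3.2), $\|w\|_0\le C\ell^Q$. The Landau–Kolmogorov interpolation inequality gives
$$\|w\|_r\le C\|w\|_0^{1/2}\|w\|_{2r}^{1/2}\le C\ell^{Q/2-1}.\tag{3.3}$$

**Step 4: the perturbation.** Let $(p_*,x_*)$ be the point attached to $\Delta$ in Step 1, and let $O=\{x\in M:|x-x_*|<\ell/2\}$. Choose a smooth function $\chi(p,x)$, with derivatives of order $j\le r$ bounded by $C\sigma^{-j}$, such that:

- $\chi=1$ where $|p-p_0|\le\theta\sigma$, $|x_1-t_0|\le\theta\sigma$ and $|x-x_*|\le\ell/4$;
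- $\chi=0$ where $|p-p_0|\ge\sigma$, or $|x_1-t_0|\ge\sigma$, or $|x-x_*|\ge\ell/3$.

In the chart, put
$$H_p(x)=x+\chi(p,x)\,w(p,x_1),$$
and extend $H_p$ by the identity. By (3.3), the $C^r$ distance from $(H_p)_p$ to the identity is at most
$$C\sigma^{-r}\ell^{Q/2-1}\le C\ell^2.$$
So each $H_p$ is a diffeomorphism supported in $O$, and $h_p=H_p^{-1}$ satisfies (1).

Put $g_p=h_p\circ f_p$, and let $x=\gamma(p,t)$ with $|p-p_0|<\theta\sigma$ and $|t-t_0|<\theta\sigma$. Then $|x-x_*|\le C\ell^2$, so $x\in O$ and $H_p(x)=f_p^m(x)$. By (3.1), we have $g_p^a(x)=f_p^a(x)\notin O$ for $0<a<m$. Therefore
$$g_p^m(x)=h_p(f_p^m(x))=x .$$
This proves (2). ∎

*Proof of Theorem 1.2.* Every neighborhood of $f$ contains a $C^r$-neighborhood for some $r$. Apply Proposition 3.1 with this $r$, and with $\theta$ such that $(1-\theta^k)\,\mathrm{Leb}\,B_k<\eta/2$.

Since $\ell$ ranges over powers of $\frac12$, the sum of $\ell$ over the pairs $(m,\ell)$ with $\ell\le e^{-Km}$ is finite. By the Borel–Cantelli lemma, almost every $p$ belongs to only finitely many sets $Z_{m,\ell}$. So by Proposition 2.6, almost every $p_0\in E(f)$ is the center of balls $B(p_0,\sigma)$ as in Proposition 3.1, with $\ell$ and $\sigma$ arbitrarily small. When $k=0$, this ends the proof.

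When $k\ge1$, Vitali's covering theorem gives finitely many such balls which are disjoint, are contained in $B_k$, have $\ell$ as small as we wish, and cover $E(f)$ up to a set of measure less than $\eta/2$. The corresponding perturbations have disjoint supports in the parameter. So, as in [Be21], they can be performed simultaneously, and the resulting family is as $C^r$-close to $f$ as we wish. We take for $V_i$ the concentric balls shrunk by the factor $\theta$. ∎

## 4. Analytic area-contracting maps of the disc

This section proves Theorem C. The idea is that an analytic almost periodic path cannot stop. It must close up, and then it bounds a region whose area is almost preserved.

Put $b=\max_{\mathbb D}|\det Df|<1$ and $\Phi=f^n-\mathrm{id}$. We call a positive number *moderate* if it lies between $e^{-Cn}$ and $e^{Cn}$, with $C$ depending only on $f$. The map $\Phi$ is holomorphic and bounded by $3$ on a complex neighborhood of $\mathbb D$ of moderate size. So its first and second derivatives have moderate bounds on a smaller such neighborhood.

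**Step 1: a curve through the almost periodic points.** Let $s_1\ge s_2$ be the singular values of $D\Phi$. Since $|\det(I+D\Phi)|\le b$, we have $s_1\ge c:=1-\sqrt b$ on $\mathbb D$.

On the set where $s_1>s_2$, let $u$ be a unit eigenvector of $D\Phi\,D\Phi^{\mathsf T}$ for the eigenvalue $s_1^2$. It is defined up to sign. Let $V$ be the zero set of $\langle\Phi,u\rangle$.

If $s_2(x)\le c/2$, the two eigenvalues differ by at least $3c^2/4$. So $u$ extends to a bounded holomorphic map on a ball about $x$ of moderate radius $\rho_0$, and the gradient of $\langle\Phi,u\rangle$ at $x$ has norm at least $c-C|\Phi(x)|/\rho_0$.

Call $x\in V$ *flat* if $s_2(x)\le c/2$ and $|\Phi(x)|\le\beta$. We choose $\beta$ moderate and so small that this gradient has norm at least $c/2$ at flat points. We also take $\beta$ smaller than half the distance from $f(\mathbb D)$ to $\partial\mathbb D$, so that flat points stay at a definite distance from $\partial\mathbb D$.

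We apply the implicit function theorem to $\langle\Phi,u\rangle$, and Cauchy's existence theorem to the unit vector field tangent to its level curves. This gives a moderate $\rho<1$ with the following property.

**Fact 4.1.** *Near a flat point $x$, the set $V$ is an analytic curve. Its arclength parametrization $\gamma$ with $\gamma(0)=x$ extends holomorphically to $|t|<\rho$, where $|\Phi\circ\gamma|\le3$ and $|\gamma(t)-x|\ge|t|/2$. The set $V\cap B(x,\rho/2)$ is a subarc of $\gamma((-\rho,\rho))$, and it cuts $B(x,\rho/2)$ into two parts of area at least $\rho^2/10$ each.*

**Step 2: many zeros make $\Phi$ small.** By Taylor's formula, there is a moderate $\rho'\le\rho/20$ such that two distinct zeros of $\Phi$ at distance at most $\rho'$ are both flat.

Suppose that a set of diameter $\rho'$ contains $N\ge2$ zeros of $\Phi$. Apply Fact 4.1 at one of them. The map $F=\Phi\circ\gamma$ has $N$ zeros in $|t|\le\rho/10$. Dividing by the corresponding Blaschke product gives
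$$|F|\le3\,(3/5)^N\qquad\text{on }|t|\le\rho/2 .$$

**Step 3: continuation.** Put
$$t_j=j\rho/4,\qquad J=8\lceil100\rho^{-2}\rceil,\qquad\epsilon=3\,(3/5)^{N2^{-J}}.$$
We will show that $\epsilon\ge e^{-Cn}$. So we can assume $\epsilon\le\min(\beta,c\rho/8)$.

We claim that, for every $j\le J$, the curve $\gamma$ continues to $t_j$, the point $\gamma(t_j)$ is flat, and
$$|F|\le3\,(3/5)^{N2^{-j}}\qquad\text{on }|t-t_j|\le\rho/2 .$$
This holds for $j=0$ by Step 2. Assume it for some $j<J$. Then $|F(t_{j+1})|\le\beta$, and Cauchy's estimate gives $|F'(t_{j+1})|\le4\epsilon/\rho\le c/2$. So $\gamma(t_{j+1})$ is flat, and by Fact 4.1 the map $F$ extends to $|t-t_{j+1}|<\rho$ with $|F|\le3$. Hadamard's three circles theorem, with center $t_{j+1}$ and radii $\rho/4$, $\rho/2$ and $\rho$, gives the bound for $j+1$. This proves the claim.

There are more than $100\rho^{-2}$ indices $j\le J$ divisible by $8$. So two of the corresponding points $\gamma(t_j)\in\mathbb D$ are at distance less than $\rho/2$, while their parameters differ by at least $2\rho$. By Fact 4.1, $\gamma$ is not injective. Being an arclength parametrization of a one-dimensional submanifold, it is periodic. Its image is a Jordan curve $\Gamma\subset\mathbb D$, of length at most $J\rho$, on which $|\Phi|\le\epsilon$.

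**Step 4: area.** By Fact 4.1, the region $U\subset\mathbb D$ bounded by $\Gamma$ has area at least $\rho^2/10$. Write $\Phi=(\Phi_1,\Phi_2)$ in the coordinates $(x_1,x_2)$. Stokes' formula gives
$$\frac{(1-b)\rho^2}{10}\le\Big|\int_U(\det Df^n-1)\Big|=\Big|\oint_\Gamma\Phi_1\,d(x_2+\Phi_2)-\Phi_2\,dx_1\Big|\le e^{Cn}\epsilon .$$
Thus $\epsilon\ge e^{-Cn}$ for a larger $C$, which means that $N\le C'n\,2^J$. The number $J$ is moderate, and $\mathbb D$ is covered by a moderate number of sets of diameter $\rho'$. Theorem C follows. ∎

## Appendix A. The area-preserving case

We prove Corollary B. Choose the charts so that the area form is a constant multiple of $dx_1\wedge dx_2$. Section 2 involves no perturbation. So only Step 4 of Proposition 3.1 and Lemma 1.3 need to be changed.

**Step 4 of Proposition 3.1.** Run Steps 1–3 with $r+2$ in place of $r$, and write $\gamma(p,t)=(t,y(p,t))$. We use the parameter $(p-p_0)/\sigma$ and the coordinates
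$$u=(x_1-t_0)/\sigma,\qquad v=(x_2-y(p,x_1))/\sigma,$$
in which the area form is still constant. The arc becomes $u\mapsto(u,0)$. Its image under $f_p^m$ becomes $u\mapsto(u+\alpha_p(u),\beta_p(u))$. By (3.3), on $|u|\le1$ the functions $\alpha$ and $\beta$ have $C^{r+2}$ norm at most $C\sigma^{-2}\ell^{Q/2-1}$.

Let $\phi_p$ be the primitive of $-(1+\alpha_p')\beta_p$ which vanishes at $0$. Let $\chi$ be a fixed bump function of the rescaled parameter and of $(u,\bar v)$. We take it equal to $1$ where these three variables have norm at most $\theta$, and supported where they have norm less than $1$. The generating function
$$\Sigma_p(u,\bar v)=u\bar v+\chi\cdot\big(\alpha_p(u)\bar v+\phi_p(u)\big)$$
defines an area-preserving diffeomorphism
$$H_p:(u,\partial_u\Sigma_p)\longmapsto(\partial_{\bar v}\Sigma_p,\bar v).$$
Where $\chi=1$, it sends $(u,0)$ to $(u+\alpha_p(u),\beta_p(u))$. It is supported within distance $C\sigma$ of the arc, and hence in $O$.

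In the original coordinates, the $C^r$ distance from $(H_p)_p$ to the identity is at most $C\sigma^{-r'}\ell^{Q/2-1}$, where $r'$ depends only on $r$. This is at most $C\ell^2$ if $Q$ was chosen large enough. The end of Step 4 is unchanged.

**Lemma 1.3.** Take $\xi_p$ Hamiltonian and equal, near $x_i(p)$, to the generator of the rotations about $x_i(p)$. Before the perturbation, $Dg_p^m(x_i(p))$ has trace $2$. After it, the trace is $2\cos\tau+c_i(p)\sin\tau$, where $c_i$ is bounded on $V'$.

For each $p$, either $L$ of the $2L$ numbers $c_i(p)$ are nonnegative, or $L$ of them are nonpositive. One of these cases occurs on at least half of the measure of $Y\cap V'$. A small $\tau$ of the opposite sign then produces $L$ elliptic orbits with small nonzero rotation angles. For $N$ given and $\tau$ small enough, their points are non-degenerate fixed points of $g_p^{Nm}$.

The proofs of Section 1.3 now apply, with $\mathcal O'_N$ the set of maps having at least $N$ elliptic orbits. This gives the first assertion of Corollary B. For $k=0$, it shows that a generic map without elliptic orbits satisfies Bowen's formula.

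Conversely, let $f$ have an elliptic point of period $m$, and fix $r$. After a small perturbation, its multipliers are not roots of unity and its first Birkhoff coefficient is nonzero. Put $f^m$ in Birkhoff normal form up to an order larger than $r+1$, and cut off the remainder in a generating function near the point. This $C^r$-small perturbation makes $f^m$ locally an integrable twist map, which has circles of periodic points. So the open set of maps with an elliptic orbit is contained in $\mathcal F$. Taking $a_n=n!$, we see that a generic map in this set has $\mathrm{gr}(f)=\infty$. ∎
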